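# The isomorphism problem for finitely presented simple groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no algorithm decides whether two finite presentations of simple groups define isomorphic groups. More precisely, isomorphism of arbitrary finitely presented groups reduces computably, as an equivalence relation, to isomorphism of simple groups of type $F_\infty$ that embed in the Brin–Thompson group $2V$. Our groups are commutator subgroups of twisted versions of the rearrangement groups of Belk and Forrest.

## 1. Introduction

Two of Dehn's three problems have long been settled for finitely presented simple groups. The word problem is uniformly solvable (Kuznetsov [Ku]), and the conjugacy problem can be unsolvable (Scott [Sc]). We settle the third, the isomorphism problem, which to our knowledge has remained open.

**Previous results.**

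- Isomorphism of finitely presented groups is undecidable (Adian and Rabin; see [M2]). Miller [M1] showed that it is universal among computably enumerable equivalence relations. It remains undecidable for residually finite groups [M1] and for finitely presented subgroups of a right-angled Artin group (Bridson [Bd]). These constructions do not produce families of simple groups.
- For finitely presented simple groups, the known undecidability results concern elements of one group. Besides Scott's theorem, they include the torsion problem in $2V$ (Belk and Bleak [BB]) and the conjugacy and Whitehead problems in $nV$ for $n\ge2$ (Salo [Sa]).
- The known results on isomorphism are classifications of particular families, such as the Higman–Thompson groups (Pardo [Pa]) and their higher-dimensional versions (Dicks and Martínez-Pérez [DM]).
- A proof of the Boone–Higman conjecture was recently announced [OA]. An embedding theorem does not by itself control the isomorphism type of the simple overgroup, and we do not use it.

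**New results.**

**Theorem A.** *There is an algorithm that takes a finite presentation of a group $\Pi$ and a word $w$ in its generators, and outputs a finite presentation of a group $\Sigma(\Pi,w)$ with the following properties.*

1. *$\Sigma(\Pi,w)$ is infinite, simple and of type $F_\infty$, and it embeds in $2V$.*
2. *If $w=w'$ in $\Pi$, then $\Sigma(\Pi,w)\cong\Sigma(\Pi,w')$.*
3. *If $w\neq1$ in $\Pi$, then $\Sigma(\Pi,w)\not\cong\Sigma(\Pi,1)$.*

Taking $\Pi$ with unsolvable word problem gives the following.

**Corollary B.** *There is a finitely presented simple group $\Sigma$ such that no algorithm decides whether a given finite presentation of a simple group defines $\Sigma$.*

The problem is in fact as hard as it could be.

**Theorem C.** *For every computably enumerable equivalence relation $E$ on $\mathbb N$, there is a computable sequence of finite presentations of infinite simple groups $\Sigma_n\le 2V$ of type $F_\infty$ such that $\Sigma_m\cong\Sigma_n$ if and only if $m\,E\,n$.*

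*In particular, there is an algorithm that turns each finite presentation $P$ into a finite presentation $P^*$ of such a simple group, so that $P_1,P_2$ define isomorphic groups if and only if $P_1^*,P_2^*$ do.*

**Method and credit.** We follow Belk and Forrest [BF]. A coloured replacement system divides a space into cells, and rearrangements are the homeomorphisms that are canonical on the cells of some partition. Their group acts on a complex of expansions. The descending links are highly connected because each contraction overlaps only boundedly many members of a large disjoint family of contractions.

We twist the canonical maps by a self-similar action of a virtually free group $G$, in the manner of Scott, Röver and Nekrashevych (see [Ne]). The action depends on two endomorphisms $\theta_1,\theta_2$ of $G$. The resulting simple group does not change when these are conjugated by an automorphism of $G$. Yet it remembers the group $G/(\ker\theta_1\ker\theta_2)$, which can have unsolvable word problem.

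Our choice of $\theta_1,\theta_2$ adapts Mihailova's fibre product, which Miller [M1] applied to the isomorphism problem. Distinguishing Thompson-like groups by Rubin's theorem and groups of germs follows [BL]; see also [BHM]. Our complex uses ideas of Stein [St] and of Farley and Hughes [FH].

We write $[f,g]=fgf^{-1}g^{-1}$.

## 2. The rearrangement groups

Let $S$ be a finite set with $k=|S|\ge3$, and let
$$G=\langle S\mid s^2=1\ (s\in S)\rangle .$$
Fix a pair $\theta=(\theta_1,\theta_2)$ of endomorphisms of $G$, and put $\theta_0=\mathrm{id}$.

Let $T$ be the tree with vertex set $G$ and edges $\{g,gs\}$, and let $\partial T$ be its set of ends. A *half-tree* is a component of $T$ minus an open edge. Let $H_s$ be the half-tree of reduced words beginning with $s$; the opposite half-tree is $sH_s$. Every half-tree equals $gH_s$ for a unique pair $(g,s)$.

### Spaces and cells

Consider the directed graph with two nodes $\mathsf x,\mathsf y$ and the following arrows:
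$$\mathsf t_1,\mathsf t_2:\mathsf x\to\mathsf x,\qquad \mathsf u_0,\mathsf u_1,\mathsf u_2:\mathsf x\to\mathsf y,\qquad (g,*):\mathsf y\to\mathsf x,\qquad (g,s):\mathsf y\to\mathsf y,$$
where $g\in G$ and $s\in S$. We call the arrows leaving $\mathsf y$ *tree arrows*.

Let $X$ consist of the infinite paths starting at $\mathsf x$, together with the expressions $p\xi$, where $p$ is a finite path from $\mathsf x$ to $\mathsf y$ and $\xi\in\partial T$. Define $Y$ in the same way using paths starting at $\mathsf y$. For a half-tree $H$, let $Y_H\subset Y$ consist of the ends of $H$ and the points whose first arrow is $(g,i)$ with $g\in H$. Put $C_s=Y_{H_s}$.

The group $G$ acts on $X$ and $Y$. It fixes each point of $\{\mathsf t_1,\mathsf t_2\}^\omega$, and
$$a\cdot\mathsf t_iz=\mathsf t_i(a\cdot z),\quad a\cdot\mathsf u_jz=\mathsf u_j(\theta_j(a)\cdot z),\quad a\cdot(g,i)z=(ag,i)z,\quad a\cdot\xi=a\xi. \tag{1}$$
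Both actions are faithful, since $\theta_0=\mathrm{id}$. For each $a\in G$ and each finite path $p$, the rules (1) give $a'\in G$ and a path $p'$ of the same length with
$$a\cdot(pz)=p'(a'\cdot z)\quad\text{for all }z. \tag{2}$$
If $p$ contains a tree arrow, then $a'=1$.

The *colours* are the sets $X$, $Y$ and $C_s$ $(s\in S)$. Their *label groups* are $L_X=L_Y=G$ and $L_{C_s}=1$. A *chart* of colour $M$ is a map from $M$ into $X$ or $Y$ of the form $z\mapsto p(a\cdot z)$, where $p$ is a finite path ending at the appropriate node. Its image is a *cell* of colour $M$. Thus the cells are the sets $pX$, $pY$ and $pY_H$.

By (2), a composite of charts is a chart. Likewise $\varphi^{-1}\chi$ is a chart whenever $\varphi,\chi$ are charts with $\operatorname{im}\chi\subset\operatorname{im}\varphi$.

A cell determines $p$, as the longest common prefix of its points. It then determines its colour and, where relevant, $H$. So a chart determines the pair $(p,a)$, and the chart of a cell of colour $M$ is unique up to precomposition with $L_M$.

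### Replacement rules

The *core* at $g\in G$ is the set of $2k+1$ cells
$$(g,*)X,\qquad (g,s)Y_{H_s},\qquad (g,s)Y_{sH_s}\qquad(s\in S).$$
They partition the set of points of $Y$ whose first arrow has the form $(g,i)$. The *subdivisions* of the colours are the following partitions.

- **(X)** The partition of $X$ into $\mathsf t_1X,\ \mathsf t_2X,\ \mathsf u_0Y,\ \mathsf u_1Y,\ \mathsf u_2Y$.
- **(E)** For each edge $e$ of $T$, the partition $E_e$ of $Y$ into the two cells $Y_H$ given by the two sides of $e$.
- **(V)** For each $g\in G$, the partition $V_g$ of $Y$ into the core at $g$ and the cells $Y_{gH_s}$, $s\in S$.
- **(C)** The partition of $C_s$ into the core at $s$ and the cells $Y_{sH_r}$, $r\ne s$.

The group $L_M$ permutes the subdivisions of $M$, so charts transport subdivisions to all cells. A *move* replaces a cell by one of its subdivisions. For example, the C-move on $Y_H$ splits off the core at the root of $H$, that is, at the vertex of $H$ next to the removed edge. If $g\in e$, then a C-move turns $E_e$ into $V_g$.

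A cell is *standard* if it arises from $X$ or $Y$ by X-moves, C-moves, and moves $pY\to pV_1$. These rules form a coloured replacement system in the sense of [BF, §2.4], with trivial gluing.

**Lemma 2.1.** *Every cell of colour $X$ is standard. Every cell of colour $Y$ is cut into standard cells by a V-move. Every cell of colour $C_s$ is cut into standard cells by finitely many C-moves.*

*Proof.* We show by induction on the length of $p$ that $pX$ is standard if $p$ ends at $\mathsf x$, and that the cells of $pV_1$ are standard if $p$ ends at $\mathsf y$. In the second case, C-moves then show that all cores following $p$ are standard, as are all $pY_H$ with $1\notin H$.

The inductive step is immediate when the last arrow is $\mathsf t_i$, $\mathsf u_j$ or $(g,*)$. If it is $(g,s)$, then $pY_{H_s}$ and $pY_{sH_s}$ are core cells, and a C-move on the latter gives $pV_1$.

It remains to treat $pY_H$ with $1\in H$. For this, apply C-moves along the geodesic from the root of $H$ to $1$. ∎

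The standard cells of $X$ form a locally finite rooted tree in which every node branches. An infinite descending chain of them intersects in exactly one point. This point is an infinite path if the prefixes grow without bound, and has the form $p\xi$ otherwise.

We topologize $X$ as the boundary of this tree, and similarly $Y$. Both are Cantor sets. By Lemma 2.1 the cells form a basis of clopen sets, so charts are homeomorphisms onto their images. Every nonempty open set contains a cell $pX$.

A map $f$ between open subsets of $X$ or $Y$ is *locally canonical* if near each point it agrees with a map
$$pz\mapsto p'(a\cdot z). \tag{3}$$
Equivalently, each point lies in a cell with a chart $\chi$ such that $f\chi$ is a chart. We then say that $f$ is *canonical* on that cell, and it is canonical on all smaller cells as well. Locally canonical injections are closed under composition and inversion.

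**Definition.** $W=W_\theta$ is the group of locally canonical homeomorphisms of $X$. Its commutator subgroup is $\Sigma_\theta$.

## 3. Finiteness properties

### The poset of expansions

A *marked cell* of colour $M$ is a class $[\varphi]=\varphi L_M$, where $\varphi:M\to X$ is a locally canonical injection. A *vertex* is a finite set of marked cells whose images partition $X$. Its *rank* is its cardinality. Every finite partition of $X$ into cells is a vertex, with the cells marked by their charts. Let $o$ be the vertex $\{X\}$.

A *move* on a vertex replaces some $[\varphi]$ by the marked cells $[\varphi\chi_i]$, where the $\chi_i$ are charts for the cells of a subdivision of $M$. Write $v\le v'$ if $v'$ is obtained from $v$ by moves. The group $W$ acts on this poset.

Conversely, suppose some marked cells $[\varphi_i]$ of $v$ have the same list of colours as a subdivision. Define $\varphi$ by $\varphi\chi_i=\varphi_i$, and replace the $[\varphi_i]$ by $[\varphi]$. We call this a *contraction* of $v$ with *support* $\{[\varphi_i]\}$.

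**Lemma 3.1.** *Any two vertices have a common upper bound.*

*Proof.* By compactness, moves turn any vertex into a partition into cells marked by their charts. By Lemma 2.1, further moves make all the cells standard. Since the standard cells form a tree, two partitions into standard cells have a common upper bound. ∎

Let $c(v)\in\mathbb Z^{k+2}$ count the marked cells of $v$ by colour. Denote the basis vectors by $\mathbf x,\mathbf y,\mathbf c_s$, and put $\mathbf c=\sum_s\mathbf c_s$. A move adds one of the following *move vectors* to $c(v)$:
$$d_X=\mathbf x+3\mathbf y,\qquad d_{E,s}=2\mathbf c_s-\mathbf y,\qquad d_{C,s}=\mathbf x+3\mathbf c-2\mathbf c_s,$$
$$d_V=\mathbf x+3\mathbf c-\mathbf y=d_{E,s}+d_{C,s}.$$

Two vertices lie in the same $W$-orbit exactly when their colour vectors agree. If $v$ has $n_M$ marked cells of colour $M$, its stabilizer is
$$W_v\cong\prod_M L_M\wr\operatorname{Sym}(n_M). \tag{4}$$

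Some vertices of large rank have no contractions, so we pass to a subposet. Let $\mathcal C$ be the real convex cone spanned by $d_X$, the $d_{E,s}$ and the $d_{C,s}$, and put
$$\mathcal V=\{v: c(v)-\mathbf x\in\mathcal C\}.$$
This set contains $o$, is $W$-invariant and is closed upwards. By Lemma 3.1, its order complex $|\mathcal V|$ is contractible.

### The complex

**Lemma 3.2.** *Let $P$ be a partition obtained from a colour $M$ by at least one move. Then the poset of subdivisions of $M$ that are $\le P$ is contractible.*

*Proof.* The poset is a point if $M\neq Y$ or if $P=E_e$. So assume that $M=Y$ and that $P$ is not of the form $E_e$.

For a nonempty finite subtree $F\subset T$, let $P_F$ consist of the cores at the vertices of $F$ and the cells $Y_H$ for the half-trees $H$ complementary to $F$. Then $P$ is obtained from some $P_F$ by moves inside the cores. Indeed, this holds for each $V_g$, and a move on a cell $Y_H$ just adds the root of $H$ to $F$.

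We have $V_g\le P$ if $g\in F$, and $E_e\le P$ if $e$ meets $F$. Every other subdivision cuts a cell $Y_H$ of $P$. The relations among subdivisions are exactly $E_e<V_g$ for $g\in e$. So the poset is a nonempty subtree of the barycentric subdivision of $T$. ∎

Call $v\le v'$ *elementary* if $v'$ arises by applying at most one move to each marked cell of $v$. The only partitions strictly between a colour and one of its subdivisions are the $E_e$ below a $V_g$. Hence subintervals of elementary intervals are elementary. Let $K\subset|\mathcal V|$ be the subcomplex of chains $v_0<\dots<v_r$ with $v_0\le v_r$ elementary.

**Lemma 3.3.** *$K$ is contractible.*

*Proof.* Let $v<v'$ be non-elementary. For $v''\in(v,v']$, let $A(v'')$ be the poset of elements of $(v,v'']$ that are elementary over $v$. Its realization is the join of the posets of Lemma 3.2, one for each marked cell of $v$ that is cut in $v''$ [Qu, Prop. 1.9]. So it is contractible.

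The posets $A(v'')$ are the lower fibres of the inclusion $A(v')\subset(v,v')$. By Quillen's fibre lemma [Qu, Prop. 1.6], the interval $(v,v')$ is contractible.

Now build $|\mathcal V|$ from $K$ by attaching the non-elementary intervals $|[v,v']|$ in order of increasing rank difference. Each is contractible. It is attached along $|[v,v')|\cup|(v,v']|$, which is the suspension of $|(v,v')|$ and so is also contractible. Hence $K\simeq|\mathcal V|$. ∎

We give $K$ a coarser CW structure. Choose $v\in\mathcal V$. For each of its marked cells, choose a chain consisting of the trivial partition followed by zero, one or two subdivisions. The product of these chains spans a product of simplices in $K$, which we call a *prism* with *bottom* $v$.

Faces of prisms are prisms. Each open simplex $v_0<\dots<v_r$ of $K$ lies in the interior of exactly one prism, found by projecting the chain to each marked cell of $v_0$. Rank extends affinely over the prisms, and is a Morse function in the sense of [BeB].

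The descending link $\operatorname{lk}_\downarrow(v)$ has one simplex for each positive-dimensional prism with top $v$. The vertices of that simplex are contractions of $v$, and they determine the prism. So $\operatorname{lk}_\downarrow(v)$ is a simplicial complex. From the definition of prisms we get the following property.

> **(J)** Let $\sigma$ be a possibly empty simplex of $\operatorname{lk}_\downarrow(v)$. Let $\delta$ be a contraction of $v$ whose support is disjoint from the supports of all members of $\sigma$. If applying $\delta$ to the bottom of the prism of $\sigma$ gives a vertex in $\mathcal V$, then $\sigma\cup\{\delta\}$ is a simplex.

### Connectivity

The next lemma adapts the criterion for grounded flag complexes in [BF, §4.2] to complexes that need not be flag or finite.

**Lemma 3.4.** *Let $L$ be a simplicial complex, and let $\Delta$ be a set of $b(n+1)+1$ vertices. Suppose each vertex $y$ is assigned a set $B(y)\subset\Delta$ of size at most $b$, which is empty if $y\in\Delta$. Put $B(\sigma)=\bigcup_{y\in\sigma}B(y)$. Suppose that $\sigma\cup\{\delta\}$ is a simplex whenever $\sigma$ is a simplex with $|\sigma\setminus\Delta|\le n+1$ and $\delta\in\Delta\setminus B(\sigma)$. Then $L$ is $n$-connected.*

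*Proof.* For $\delta\in\Delta$, let $L_\delta$ be the subcomplex of simplices $\sigma$ with $|\sigma\setminus\Delta|\le n+1$ and $\delta\notin B(\sigma)$. For nonempty $J\subset\Delta$, the intersection $\bigcap_{\delta\in J}L_\delta$ is a cone with any element of $J$ as apex. So $\bigcup_\delta L_\delta$ is contractible by the nerve theorem. It contains the $n$-skeleton of $L$, because $|\Delta|>b(n+1)$. ∎

**Lemma 3.5.** *From $n$ and $k$ one can compute $N\geq 1$ such that $\operatorname{lk}_\downarrow(v)$ is $n$-connected for every $v\in\mathcal V$ of rank greater than $N$.*

*Proof.* Compute finitely many integral linear forms $\lambda_i$ with $\mathcal C=\bigcap_i\{\lambda_i\ge0\}$. Let $\mu$ be the largest value of any $\lambda_i$ on a move vector. Put
$$b=3k+1,\qquad m=b(n+1)+1,\qquad q=2m+(n+1)\mu .$$
Every support has at most $b$ elements.

Write $c(v)-\mathbf x=\sum_\tau n_\tau d_\tau$ with real $n_\tau\ge0$, where $\tau$ runs over $X$, $(E,s)$ and $(C,s)$. We claim that if the rank is large, then for some $\tau$ we have $n_\tau\ge q$ and $v$ has $m$ contractions of type $\tau$ with disjoint supports. Note that only the $\mathbf y$-coordinate of a move vector can be negative.

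- If some $n_{E,s}\ge q$, then $v$ has at least $2q$ marked cells of colour $C_s$. Each contraction needs two.
- If some $n_{C,s}\ge q$, then $c(v)\ge q\,d_{C,s}$ coordinatewise. Each contraction needs the colours $d_{C,s}+\mathbf c_s\le2d_{C,s}$.
- Otherwise $n_X\ge(k+1)q$, once the rank exceeds a computable bound $N$. Then $v$ has at least $q$ marked cells of colour $X$, and at least $3n_X-kq\ge3q$ of colour $Y$. Each contraction needs two of the former and three of the latter.

This proves the claim. Let $\Delta$ be the set of these $m$ contractions. For $y\notin\Delta$, let $B(y)$ consist of the members of $\Delta$ whose support meets that of $y$.

Take a possibly empty simplex $\sigma$ and a contraction $\delta\in\Delta\setminus\sigma$ as in Lemma 3.4. Let $v'$ be the bottom of the prism of $\sigma$, and let $v''$ be the result of applying $\delta$ to $v'$. By (J), it suffices to check that $\lambda_i(c(v'')-\mathbf x)\ge0$ for all $i$.

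If $\lambda_i(d_\tau)=0$, this holds because $v'\in\mathcal V$. Otherwise $\lambda_i(d_\tau)\ge1$. The vector $c(v)-c(v'')$ is a sum of at most $m$ copies of $d_\tau$ and at most $n+1$ further move vectors. Hence
$$\lambda_i(c(v'')-\mathbf x)\ \ge\ (n_\tau-m)\lambda_i(d_\tau)-(n+1)\mu\ \ge\ 0 .$$
So Lemma 3.4 applies. ∎

**Proposition 3.6.** *$W_\theta$ has type $F_\infty$, and a finite presentation of it can be computed from $S$ and $\theta$.*

*Proof.* By Lemmas 3.3 and 3.5 and the Morse lemma [BeB], the subcomplex $K^{\le N}$ of prisms whose vertices have rank at most $N$ is $n$-connected.

It has finitely many orbits of prisms. Indeed, only finitely many colour vectors occur, and $G$ has finitely many orbits of vertices, edges and incident pairs in $T$. Vertex and edge stabilizers in $T$ are finite. So by (4), each prism stabilizer contains a finite direct power of $G$ with finite index, and hence has type $F_\infty$. By Brown's criterion [B2], $W$ has type $F_{n+1}$. This holds for every $n$.

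For effectiveness take $n=1$, and orient the edges upwards. Choose the following data:

- a subtree $\mathcal T$ of the 1-skeleton of $K^{\le N}$ containing one vertex from each orbit;
- one edge $e$ from each orbit, starting in $\mathcal T$, with the edges of $\mathcal T$ among those chosen;
- for each such $e$, an element $g_e\in W$ carrying a vertex of $\mathcal T$ to the end of $e$, with $g_e=1$ for $e\subset\mathcal T$.

Brown's presentation theorem [B1, Thm. 1] says that $W$ is the free product of the groups $W_v$ $(v\in\mathcal T)$ and the free group on the $g_e$, modulo three kinds of relation. First, $g_e=1$ for $e\subset\mathcal T$. Second, for each generator $h$ of the stabilizer $W_e$, the word $g_e^{-1}hg_e$ equals the corresponding element of a vertex group. Third, for one 2-cell in each orbit, the word obtained by tracing its boundary equals the corresponding element of a vertex group.

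We check that all of this can be computed. A locally canonical injection $f$ on a clopen set is given by a finite table: charts $\chi_i$ whose images partition the domain, together with the charts $f\chi_i$. Using (1), tables can be refined, composed and inverted. They can also be compared, since a chart determines $(p,a)$. So equality in $W$ is decidable. Equality of two vertices, when it holds, can be verified by searching for labels.

To build $\mathcal T$, start at $o$. Repeatedly apply a move or a contraction to a vertex already constructed, so as to reach a vertex of $K^{\le N}$ with a new colour vector. The vectors reachable in one step depend only on the current vector. Since $K^{\le N}$ is connected, this finite process reaches every orbit.

Formula (4) gives finite presentations of the $W_v$. Orbit representatives of edges and 2-cells are listed from the definition of prisms. Each $W_e$ is a product as in (4) over the unmoved marked cells, times the stabilizer of the subdivision in $L_M$. That last group is $G$, of order two, or trivial, so $W_e$ has explicit generators. The element $g_e$ is obtained by matching marked cells of equal colours.

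Finally, the words occurring in the relations exist, and they are characterized by equalities of elements and of vertices. So exhaustive search finds them. ∎

## 4. The simple groups

**Lemma 4.1.** *$W$ is generated by involutions. Hence $\Sigma_\theta$ has finite index in $W$.*

*Proof.* Let $W_0$ be the subgroup generated by all involutions. By (4) it contains every vertex stabilizer.

Call the moves of types X, V and C *full*. The $k+2$ vectors $d_X,d_V,d_{C,s}$ are linearly independent. Indeed, modulo their real span we have $\mathbf c_s=\mathbf y/2$ and $\mathbf x=-3\mathbf y$. Then $d_V=(3k/2-4)\mathbf y$, which forces $\mathbf y=0$.

*Claim.* If $v_1,v_2$ are obtained from a vertex $v$ by full moves and $c(v_1)=c(v_2)$, then $v_1\in W_0v_2$.

By independence, the two sequences contain equally many moves on each colour. We induct on their length. Suppose the first sequence begins with a move $\nu$ on a marked cell of colour $M$. Let $v'$ be the vertex of the second sequence just before its first move on colour $M$. Then $\nu$ is still available at $v'$.

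The group $W_{v'}$ is transitive on the full moves of colour $M$ at $v'$. So, after translating the rest of the second sequence by an element of $W_{v'}$, we may assume that its next move is $\nu$. This move commutes with the earlier ones and can be made first. The claim follows by induction.

Now let $g\in W$. Choose a partition $v$ into standard cells, none of colour $Y$, on each of which $g$ is canonical. By Lemma 2.1, after further C-moves both $v$ and $gv$ are partitions into standard cells. So both arise from $o$ by full moves. The claim gives $gv\in W_0v$, and therefore $g\in W_0W_v=W_0$.

Since $W$ is finitely generated, its abelianization is finite. ∎

The next argument is the usual one of Higman and Epstein. Suppose $A\subset X$ is clopen and $f:A\to X$ is a locally canonical injection with $A\cap f(A)=\emptyset$. The *swap* $A\leftrightarrow f(A)$ is the element of $W$ equal to $f$ on $A$, to $f^{-1}$ on $f(A)$, and to the identity elsewhere. Call an element *small* if it is supported in a proper clopen set.

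**Lemma 4.2.** *Let $A\subsetneq X$ be clopen.*

1. *Every $g\in W$ is a product of two small elements.*
2. *Every $g\in W$ agrees on $A$ with an element of $\Sigma_\theta$.*
3. *For every nonempty open $B$, some element of $\Sigma_\theta$ maps $A$ into $B$.*

*Proof.* If $g\ne1$, choose a nonempty clopen $D$ with $D\cap gD=\emptyset$ and $D\cup gD\ne X$. The swap $\sigma:D\leftrightarrow gD$ and the element $\sigma g$ are both small. This proves (1).

Choose disjoint cells $pX\subset X\setminus A$ and $p'X\subset B$. The swap $A\leftrightarrow pA$ followed by the swap $pA\leftrightarrow p'A$ maps $A$ into $B$. This proves (3) with $W$ in place of $\Sigma_\theta$.

Write $g=g_1g_2$ with each $g_i$ small. By the previous paragraph, $g_i$ has a conjugate $h_i$ supported outside $A$. Then $gh_1^{-1}h_2^{-1}$ lies in $\Sigma_\theta$ and agrees with $g$ on $A$. This proves (2), and (3) follows. ∎

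**Proposition 4.3.** *$\Sigma_\theta$ is an infinite simple group of type $F_\infty$, and a finite presentation of it can be computed from $S$ and $\theta$.*

*Proof.* The assertions about type $F_\infty$ and presentations follow from Proposition 3.6, Lemma 4.1 and the Reidemeister–Schreier algorithm. The group is infinite because it has finite index in $W$, which contains $G$.

Let $N_0\trianglelefteq W$ be generated by the commutators $[f,g]$ with $f,g$ supported in a common proper clopen set. We first show that $N_0=\Sigma_\theta$. Let $f,g$ be supported in proper clopen sets $A,B$ respectively. Choose $pX\subset X\setminus A$ so small that neither $A\cup pX$ nor $B\cup pX$ is $X$. Let $\sigma$ be the swap $A\leftrightarrow pA$. Modulo $N_0$, the element $f$ equals $\sigma f\sigma$, which commutes with $g$. By Lemma 4.2(1), $W/N_0$ is abelian.

Now let $1\ne h\in N\trianglelefteq\Sigma_\theta$. Choose a nonempty clopen $B$ with $B\cap hB=\emptyset$. Let $f,g$ be supported in a proper clopen set $A$. We must show that $[f,g]\in N$.

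By Lemma 4.2(3) we may assume $A\subsetneq B$. Multiply $f$ and $g$ by conjugates of their inverses supported in disjoint parts of $B\setminus A$. This gives $f',g'\in\Sigma_\theta$, supported in $B$, with $[f',g']=[f,g]$. Since $hf'^{-1}h^{-1}$ commutes with $f'$ and $g'$, we get
$$[f,g]=[[f',h],g']\in N.\qquad∎$$

**Proposition 4.4.** *$W_\theta$ embeds in $2V$.*

*Proof.* Brin's group $2V$ [Bn] consists of the homeomorphisms of $\{0,1\}^\omega\times\{0,1\}^\omega$ that are locally products of two prefix replacements. We encode paths by two sequences.

Let $A=\{\mathsf t_1,\mathsf t_2,\#\}^\omega$. Consider the finite automaton with states $\mathsf x,\mathsf y,\mathsf c_s$ $(s\in S)$ and the following transitions.

- From $\mathsf x$, each letter $j\in\{0,1,2\}$ leads to $\mathsf y$.
- From $\mathsf y$, and from $\mathsf c_r$ with $r\ne s$, the letter $s$ leads to $\mathsf c_s$.
- From $\mathsf y$ and from each $\mathsf c_r$, the letter $[*]$ leads to $\mathsf x$, and each letter $[s]$ leads to $\mathsf y$.

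Let $B_X,B_Y$ be the sets of infinite words readable from $\mathsf x,\mathsf y$. Put $\hat X=A\times B_X$ and $\hat Y=A\times B_Y$. Let the arrows act by
$$\mathsf t_i(\alpha,\beta)=(\mathsf t_i\alpha,\beta),\qquad \mathsf u_j(\alpha,\beta)=(\#\alpha,j\beta),\qquad (g,i)(\alpha,\beta)=(\alpha,g[i]\beta),$$
with $g$ written as a reduced word.

Let $G$ act trivially on $A$. On $B_Y$, let it act by left multiplication on the initial finite or infinite reduced word. On $B_X$, put $a\cdot j\beta=j(\theta_j(a)\cdot\beta)$. The first three rules of (1) then hold in this model, and hence so does (2).

Reading off arrows one at a time defines a continuous surjection $\pi:\hat X\to X$. If an infinite reduced word is met, we record it as an end and forget the rest of $\alpha$. Each map (3) lifts through $\pi$ to the map given by the same formula.

A canonical map on a cell determines its formula, and restrictions and composites are computed by (2). So the local lifts agree on overlaps and define an injective homomorphism $W\to\operatorname{Homeo}(\hat X)$. Each lift is locally a product of two prefix replacements. In the second factor, the old and new prefixes can be taken to end in the same state.

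Finally, encode the letters of $A$, and the transitions out of each state, by complete binary prefix codes. This identifies $\hat X$ with $\{0,1\}^\omega\times\{0,1\}^\omega$ and carries $W$ into $2V$. ∎

## 5. What $\Sigma_\theta$ forgets and what it remembers

**Proposition 5.1.** *Let $\alpha\in\operatorname{Aut}(G)$, and put $\theta'_j=\alpha\theta_j\alpha^{-1}$ for $j=1,2$. Then $\Sigma_\theta\cong\Sigma_{\theta'}$.*

*Proof.* The automorphism $\alpha$ is a quasi-isometry of $T$, so it extends to a homeomorphism of the compact space $G\cup\partial T$. Define bijections $h$ of $X$ and $Y$ by replacing every tree arrow $(g,i)$ by $(\alpha(g),i)$, and a final end $\xi$ by $\alpha(\xi)$.

The map $h$ sends $pX$ to $h(p)X$ and $pY$ to $h(p)Y$. For a half-tree $H$, the set $\alpha(H\cup\partial H)$ is clopen. So it is a finite union of vertices and of half-trees with their ends, and hence $h(pY_H)$ is open. The same applies to $h^{-1}$, so $h$ is a homeomorphism.

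By (1), $h$ conjugates the $\theta$-action of $a$ to the $\theta'$-action of $\alpha(a)$. It therefore conjugates the maps (3) for $\theta$ onto the maps (3) for $\theta'$. Thus $hW_\theta h^{-1}=W_{\theta'}$. ∎

Put
$$Q_\theta=G/(\ker\theta_1\cdot\ker\theta_2).$$

**Proposition 5.2.** *If $\Sigma_\theta\cong\Sigma_{\theta'}$ and $Q_\theta$ is not cyclic, then $Q_\theta\cong Q_{\theta'}$.*

*Proof.* We use Rubin's theorem [Ru, BEM] in the following form. Consider faithful actions on Cantor sets such that, for each open $U$, the elements supported in $U$ act on $U$ with all orbits dense. Then every isomorphism between two groups acting in this way is induced by a homeomorphism.

The action of $\Sigma_\theta$ has this property. Let $z\in U$, and let $B\subset U$ be nonempty and open. Choose disjoint cells $pX,p'X\subset B\setminus\{z\}$, and a clopen neighbourhood $A\subset U$ of $z$ missing both. The commutator of the swaps $A\leftrightarrow pA$ and $A\leftrightarrow p'A$ is supported in $U$ and sends $z$ into $B$.

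Let $\Gamma_z$ be the group of germs at $z$ of elements of $\Sigma_\theta$ fixing $z$. Call the germ of $f$ *degenerate* if $z$ lies in the closure of the interior of $\operatorname{Fix}(f)$. The degenerate germs generate a normal subgroup $N_z$. By Rubin's theorem, the set of isomorphism types of the groups $\Gamma_z/N_z$ is an invariant of the abstract group $\Sigma_\theta$. We compute these groups.

Every germ of a locally canonical map $f$ fixing $z$ belongs to $\Gamma_z$. To see this, restrict $f$ to a small clopen neighbourhood $A$ of $z$, and choose $pX$ disjoint from $A\cup f(A)$. The swaps $A\leftrightarrow pA$ and $pA\leftrightarrow f(A)$ compose to an extension of $f|_A$ in $W$. Now apply Lemma 4.2(2).

For the germ of a map (3), put $\ell=|p'|-|p|$. This is the amount by which the map changes the length of $q$ at nearby points $q\xi$. Such points are dense, so $\ell:\Gamma_z\to\mathbb Z$ is a well-defined homomorphism, and it vanishes on degenerate germs. There are three kinds of point.

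*Case 1: $z=q\xi$.* By (2), each germ has the form $qy\mapsto q(a\cdot y)$ with $a\xi=\xi$. The stabilizer of $\xi$ in $G$ is cyclic, because $G$ acts freely on the vertices of $T$. So $\Gamma_z$ is cyclic.

*Case 2: $z$ contains infinitely many tree arrows.* By (2), each germ has the form $py\mapsto p'y$, where $p$ and $p'$ are prefixes of $z$. So $\ell$ is injective and $\Gamma_z$ is cyclic.

*Case 3: $z=qz_0$ with $z_0\in\{\mathsf t_1,\mathsf t_2\}^\omega$.* Conjugating by $y\mapsto qy$, we may assume $z=z_0$. The germs are those of the maps $py\mapsto p'(a\cdot y)$, where $a\in G$ and $p,p'$ are prefixes of $z$ followed by the same tail.

The action of $G$ commutes with prefixing by $\mathsf t_i$. Also, each $a\ne1$ acts nontrivially on $p\mathsf u_0Y$ for every prefix $p$ of $z$. Hence
$$\Gamma_z\cong\ell(\Gamma_z)\times G,$$
and $\ell(\Gamma_z)=0$ if $z$ is not eventually periodic.

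Degenerate germs lie in the factor $G$. If $\theta_j(a)=1$ for $j=1$ or $j=2$, then $a$ fixes every $p\mathsf u_jY$ pointwise, so its germ is degenerate. Otherwise $a$ changes the first tree arrow of every point that has one. These points are dense, so the germ of $a$ is not degenerate. Therefore $N_z=\ker\theta_1\cdot\ker\theta_2$, and
$$\Gamma_z/N_z\cong\ell(\Gamma_z)\times Q_\theta .$$

In particular, $Q_\theta$ occurs as some $\Gamma_z/N_z$. Since it is not cyclic, it must be isomorphic to $Q_{\theta'}$ or to $\mathbb Z\times Q_{\theta'}$. The second is impossible, because $Q_\theta$ is generated by involutions. ∎

## 6. Proof of Theorem A

Replace $\Pi$ by $\Pi*\operatorname{Sym}(3)$, and let $h_1,\dots,h_r$ be its generators.

**Step 1: a test group.** We use the form of the Adian–Rabin construction given in [M2, Lemma 3.6]. Let $L_w$ be obtained from the presentation of $\Pi$ by adding generators $a,b,c$ and the relations
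$$a^{-1}ba=c^{-1}b^{-1}cbc,\qquad a^{-2}b^{-1}aba^2=c^{-2}b^{-1}cbc^2,$$
$$a^{-(3+i)}h_ib\,a^{3+i}=c^{-(3+i)}bc^{3+i}\qquad(1\le i\le r),$$
$$a^{-3}(w^{-1}b^{-1}wb)a^3=c^{-3}bc^3 .$$

If $w\ne1$ in $\Pi$, then $L_w$ is an amalgam of $\Pi*\langle a\rangle*\langle b\rangle$ with a free group, so $\Pi$ embeds in $L_w$. If $w=1$, then $b$, $c$, $a$ and the $h_i$ are killed in turn, so $L_w=1$.

Rename the generators $f_1,\dots,f_m$ and the relators $\rho_1,\dots,\rho_n$, so that only $\rho_n=\rho_n(w)$ depends on $w$.

**Step 2: involutions.** Let $U=\langle x_1,\dots,x_{2m}\mid x_i^2\rangle$. Regard the $\rho_l$ as elements of $U$ by putting $f_i=x_{2i-1}x_{2i}$. Let $R_w$ be their normal closure in $U$, and let $R_0$ be the normal closure of $\rho_1,\dots,\rho_{n-1}$.

The group $U/R_w$ arises from $L_w$ by adjoining, for each $i$, an involution that inverts $f_i$. This is an iterated amalgam with the groups $\langle f_i\rangle\rtimes\mathbb Z/2$. So $U/R_w$ contains $\operatorname{Sym}(3)$ if $w\ne1$ in $\Pi$. If $w=1$, it is a free product of $m$ groups of order two.

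**Step 3: the endomorphisms.** Let $S$ consist of the $x_i$ and new letters $y_{l,i}$, for $1\le l\le n$ and $1\le i\le2m$. Then $U$ is a free factor of $G$. Define $\theta^w=(\theta_1,\theta_2)$ by
$$\theta_1(x_i)=\theta_2(x_i)=x_i,\qquad \theta_1(y_{l,i})=\rho_lx_i\rho_l^{-1},\qquad \theta_2(y_{l,i})=x_i .$$
Both maps are retractions onto $U$. Put $\Sigma(\Pi,w)=\Sigma_{\theta^w}$. Propositions 4.3 and 4.4 give the algorithm and assertion (1).

The kernel of $\theta_2$ is normally generated by the elements $y_{l,i}x_i$. So its image under $\theta_1$ is the normal closure in $U$ of the commutators $[\rho_l,x_i]$. That is,
$$\theta_1(\ker\theta_2)=[R_w,U],\qquad\text{and hence}\qquad Q_{\theta^w}\cong U/[R_w,U]. \tag{5}$$
Let $G_0$ be the free factor generated by $U$ and the $y_{l,i}$ with $l<n$. The same argument gives
$$\theta_1(G_0\cap\ker\theta_2)=[R_0,U]. \tag{6}$$

**Step 4: assertion (2).** Suppose $w=w'$ in $\Pi$. Then $w$ and $w'$ differ by an element of $R_0$, and this element is central in $U/[R_0,U]$. Since $w$ occurs in $\rho_n(w)$ only inside a commutator,
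$$\rho_n(w')\rho_n(w)^{-1}\in[R_0,U].$$
By (6), there is $\gamma\in G_0$ with $\theta_2(\gamma)=1$ and $\theta_1(\gamma)=\rho_n(w')\rho_n(w)^{-1}$.

Let $\alpha$ be the automorphism of $G$ that fixes $G_0$ pointwise and sends each $y_{n,i}$ to $\gamma y_{n,i}\gamma^{-1}$. Checking on generators gives $\theta^w_j\alpha=\theta^{w'}_j$ for $j=1,2$. These maps take values in $U$, which $\alpha$ fixes pointwise. Hence $\alpha^{-1}\theta_j^w\alpha=\theta_j^{w'}$, and Proposition 5.1 gives $\Sigma(\Pi,w)\cong\Sigma(\Pi,w')$.

**Step 5: assertion (3).** By (5), $Q_{\theta^w}$ is a central extension of $U/R_w$. If $w\ne1$ in $\Pi$, then a lift of a 3-cycle in $\operatorname{Sym}(3)$ is a non-central element of $Q_{\theta^w}$ whose cube is central. In particular, $Q_{\theta^w}$ is not cyclic.

If $w=1$, then $U/R_w$ has trivial centre and no element of order three. An element of $Q_{\theta^1}$ with central cube therefore has trivial image in this quotient, and so is central.

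Thus $Q_{\theta^w}\not\cong Q_{\theta^1}$ whenever $w\ne1$ in $\Pi$. Proposition 5.2 gives $\Sigma(\Pi,w)\not\cong\Sigma(\Pi,1)$. ∎

## 7. Proof of Theorem C

Write *ceer* for a computably enumerable equivalence relation on $\mathbb N$. A ceer $R$ is *precomplete* if for every partial computable function $\psi$ there is a total computable $f$ with $f(n)\,R\,\psi(n)$ whenever $\psi(n)$ is defined. Any ceer containing a precomplete ceer is again precomplete.

We use the following theorem of Bernardi and Sorbi [BS]; see also [GG].

> If $R$ is a precomplete ceer with infinitely many classes, then for every ceer $E$ there is a total computable $f$ such that $m\,E\,n$ if and only if $f(m)\,R\,f(n)$.

Let $\Phi(\langle e,x\rangle)=\phi_e(x)$ be a universal partial computable function. Let $E_0$ be the ceer generated by the pairs $(n,\Phi(n))$. It is precomplete, since for $\psi=\phi_e$ we can take $f(x)=\langle e,x\rangle$. Two numbers are $E_0$-equivalent exactly when their forward orbits under $\Phi$ meet. Fix distinct $n_0,n_1$ outside the domain of $\Phi$. They are inequivalent.

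The group
$$\langle a_0,a_1,\dots\mid a_{n_0}=1,\ a_m=a_n\text{ whenever }m\,E_0\,n\rangle$$
is recursively presented. It is free on the classes other than that of $n_0$. By the Higman–Neumann–Neumann two-generator embedding and Higman's embedding theorem [Hi], it embeds in a finitely presented group $\Pi$, with the $a_n$ represented by a computable sequence of words $w_n$.

Define $m\,R\,n$ to mean $\Sigma(\Pi,w_m)\cong\Sigma(\Pi,w_n)$. This is a ceer, because isomorphism of finite presentations is computably enumerable. By Theorem A(2) it contains $E_0$, so it is precomplete. By Theorem A(2) and (3), the numbers $n_0$ and $n_1$ are not $R$-equivalent.

If $R$ had finitely many classes, then each class would be decidable. Apply precompleteness to the partial function equal to $n_0$ and $n_1$ on the two members of a computably inseparable pair of computably enumerable sets. This would produce a decidable separating set, a contradiction. So $R$ has infinitely many classes.

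The Bernardi–Sorbi theorem now gives the first statement, with $\Sigma_n=\Sigma(\Pi,w_{f(n)})$. For the second, take $E$ to be isomorphism of finite presentations. ∎

## References

- **[BB]** J. Belk, C. Bleak, *Some undecidability results for asynchronous transducers and the Brin–Thompson group 2V*, Trans. Amer. Math. Soc. 369 (2017).
- **[BEM]** J. Belk, L. Elliott, F. Matucci, *A short proof of Rubin's theorem*, arXiv:2203.05930.
- **[BF]** J. Belk, B. Forrest, *Rearrangement groups of fractals*, Trans. Amer. Math. Soc. 372 (2019); arXiv:1510.03133.
- **[BHM]** J. Belk, J. Hyde, F. Matucci, *Finite germ extensions*, arXiv:2407.03149.
- **[BS]** C. Bernardi, A. Sorbi, *Classifying positive equivalence relations*, J. Symbolic Logic 48 (1983).
- **[BeB]** M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
- **[BL]** C. Bleak, D. Lanoue, *A family of non-isomorphism results*, Geom. Dedicata 146 (2010).
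- **[Bd]** M. Bridson, *On the subgroups of right-angled Artin groups and mapping class groups*, Math. Res. Lett. 20 (2013).
- **[Bn]** M. Brin, *Higher dimensional Thompson groups*, Geom. Dedicata 108 (2004).
- **[B1]** K. Brown, *Presentations for groups acting on simply-connected complexes*, J. Pure Appl. Algebra 32 (1984).
- **[B2]** K. Brown, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987).
- **[DM]** W. Dicks, C. Martínez-Pérez, *Isomorphisms of Brin–Higman–Thompson groups*, Israel J. Math. 199 (2014).
- **[FH]** D. Farley, B. Hughes, *Finiteness properties of locally defined groups*, arXiv:2010.08035.
- **[GG]** S. Gao, P. Gerdes, *Computably enumerable equivalence relations*, Studia Logica 67 (2001); arXiv:1012.0944.
- **[Hi]** G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).
- **[Ku]** A. V. Kuznetsov, *Algorithms as operations in algebraic systems*, Uspekhi Mat. Nauk 13 (1958).
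- **[M1]** C. F. Miller III, *On Group-Theoretic Decision Problems and Their Classification*, Ann. of Math. Studies 68, 1971.
- **[M2]** C. F. Miller III, *Decision problems for groups: survey and reflections*, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, 1992.
- **[Ne]** V. Nekrashevych, *Cuntz–Pimsner algebras of group actions*, J. Operator Theory 52 (2004).
- **[OA]** OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture*, preprint, 2026, github.com/openai/math.
- **[Pa]** E. Pardo, *The isomorphism problem for Higman–Thompson groups*, J. Algebra 344 (2011).
- **[Qu]** D. Quillen, *Homotopy properties of the poset of nontrivial p-subgroups of a group*, Adv. Math. 28 (1978).
- **[Ru]** M. Rubin, *On the reconstruction of topological spaces from their groups of homeomorphisms*, Trans. Amer. Math. Soc. 312 (1989).
- **[Sa]** V. Salo, *Conjugacy problems in higher-dimensional Thompson groups*, arXiv:2610.11124.
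- **[Sc]** E. A. Scott, *A finitely presented simple group with unsolvable conjugacy problem*, J. Algebra 90 (1984).
- **[St]** M. Stein, *Groups of piecewise linear homeomorphisms*, Trans. Amer. Math. Soc. 332 (1992).
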